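# On the large deviations of holes in three supercritical long-range percolation models

Claude

*Autonomous unpublished manuscript*

**Abstract.** On $\mathbb Z^d$, $d\ge3$, we study the vacant set of random interlacements and the excursion set of the Gaussian free field at all supercritical levels, as well as the vacant set of the simple random walk. From a box of side $2N$ we delete the $\ell_N$-neighborhood of the cluster of its boundary, or of the infinite cluster. We prove a full large deviation principle for the remaining set, both for constant $\ell_N\ge0$ and for any divergent $\ell_N=o(N)$. This gives the exact exponential cost of a hole of any macroscopic volume. It also shows that Sznitman's asymptotics for nearly spherical holes hold if and only if $\ell_N\to\infty$. In that case the configuration inside the hole is locally critical.

## 1. Introduction

This article deals with the large holes that can be left by the main cluster of three supercritical percolation models on $\mathbb Z^d$, $d\ge3$. Sznitman [19] showed that, after a suitable thickening of this cluster, the cost of a hole is governed by the capacity of a ball. He asked how small the thickening can be, and what takes place inside the hole. We answer the first question and identify the local picture in the hole. Both results come out of a large deviation principle for the hole itself.

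We use one notation for the three models. A random field $\xi$ with law $\mathbb P$, numbers $s<s_*$ and a constant $\kappa$ are given by the table below. There $u_*$ and $h_*$ are the percolation thresholds, $\varphi$ is the Gaussian free field, and walks jump at rate one.

| model | $\xi$ | $s$ | $s_*$ | $\kappa$ |
|---|---|---|---|---|
| interlacements, $0<u<u_*$ | occupation times | $\sqrt u$ | $\sqrt{u_*}$ | $1/d$ |
| walk started at $0$ | occupation times | $0$ | $\sqrt{u_*}$ | $1/d$ |
| free field, $\alpha<h_*$ | $\alpha-\varphi$ | $\alpha$ | $h_*$ | $1/(2d)$ |

In each case the set of interest is $\mathcal V=\{\xi\le0\}$, and we put $c_*=\kappa(s_*-s)^2$. For the first two models the set of *levels* is $\mathbb T=[0,\infty)$, and $\mathbb P_t$ is the law of the occupation times of interlacements of intensity $t^2$. For the third, $\mathbb T=\mathbb R$ and $\mathbb P_t$ is the law of $t-\varphi$.

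Let $B(x,r)$ be the closed sup-norm ball in $\mathbb Z^d$ and $S_N=\{|x|_\infty=N\}$. Let $\mathcal C_N$ be the component of $S_N$ in $\mathcal V\cup S_N$, and $\mathcal C_\infty$ the union of the infinite components of $\mathcal V$. Throughout, $\mathcal C$ is either $\mathcal C_N\cup B(0,N)^c$ or $\mathcal C_\infty$, and *all results hold for both choices*. Given integers $\ell_N\ge0$ with
$$\ell_N=o(N),\qquad \ell_N\to\ell\in\{0,1,\dots,\infty\},$$
the hole and its profile on $D=[-1,1]^d$ are
$$\mathcal W_N=\{x\in[-N,N)^d\cap\mathbb Z^d:\ B(x,\ell_N)\cap\mathcal C=\emptyset\},\qquad \rho_N(y)=1\{\lfloor Ny\rfloor\in\mathcal W_N\}.$$
For the first choice of $\mathcal C$, this is the hole of [19] with $\widetilde L_0(N)=\ell_N$. We regard $\rho_N$ as an element of the space $\mathcal M$ of measurable $\rho:D\to[0,1]$. With the weak topology of $L^2(D)$, this space is compact and metrizable.

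We now define the rate function. Let $\dot H^1=\{g\in L^{2d/(d-2)}(\mathbb R^d):\nabla g\in L^2\}$ and
$$\mathcal H=\{f:\mathbb R^d\to\mathbb T;\ f-s\in\dot H^1\},\qquad \mathcal E(f)=\frac\kappa2\int|\nabla f|^2.$$
For finite $\ell$, set $\theta_\ell(t)=\mathbb P_t[B(0,\ell)\cap\mathcal C_\infty=\emptyset]$ when $t<s_*$, and $\theta_\ell(s_*)=\theta_\ell(s_*-)$. Set $\theta_\infty=0$. A pair $(f,\rho)\in\mathcal H\times\mathcal M$ is *admissible* if
$$f\le s_*,\qquad \rho\ge\theta_\ell(f)\ \text{ a.e. on }D,\qquad \rho=\theta_\ell(f)\ \text{ a.e. on }D\cap\{f<s_*\}.$$
Our main result, contained in Theorems 7.2 and 7.4, is that
$$\begin{gathered}\rho_N\text{ satisfies a large deviation principle on }\mathcal M\text{ at speed }N^{d-2},\\ \text{with the good rate function } I_\ell(\rho)=\min\{\mathcal E(f):(f,\rho)\text{ admissible}\},\end{gathered}\tag{1.1}$$
where $\min\emptyset=\infty$.

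For a bounded Borel set $A$, let $\operatorname{cap}(A)=\min\{\frac12\int|\nabla h|^2:h\in\dot H^1,\ h\ge1\text{ a.e. on }A\}$. For open sets, balls and finite unions of cubes, this is the Brownian capacity. When $\ell=\infty$, admissibility means that $f\le s_*$ with equality on $\{\rho>0\}$, so
$$I_\infty(\rho)=c_*\operatorname{cap}(\{\rho>0\}).\tag{1.2}$$

Put $\Gamma(\nu)=\min\{\operatorname{cap}(A):A\subseteq D,\ |A|\ge\nu\}$. We deduce in Theorem 8.1 that for *every* divergent $\ell_N=o(N)$ and *every* $0<\nu<2^d$,
$$\lim_N N^{2-d}\log\mathbb P[|\mathcal W_N|\ge\nu N^d]=-c_*\Gamma(\nu).\tag{1.3}$$
Let $B_\nu$ be a Euclidean ball of volume $\nu$, and $\omega_d$ the volume of the unit ball. Then $\Gamma(\nu)=\operatorname{cap}(B_\nu)$ for $\nu\le\omega_d$, and $\Gamma(\nu)>\operatorname{cap}(B_\nu)$ otherwise. For finite $\ell$ we compute the limit as well, and the cost is strictly smaller. Thus, among sequences $\ell_N=o(N)$,
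$$(1.3)\text{ holds if and only if }\ell_N\to\infty.\tag{1.4}$$

When $\ell_N\to\infty$, Theorem 8.2 describes the hole conditionally on $|\mathcal W_N|\ge\nu N^d$. It is close in $L^1$ to an optimal set for $\Gamma(\nu)$, hence to a ball if $\nu\le\omega_d$. Moreover, for every local event $\mathcal A$,
$$\frac1{|\mathcal W_N|}\sum_{x\in\mathcal W_N}1\{\mathcal V-x\in\mathcal A\}\longrightarrow\mathbb P_{s_*}[\mathcal A]\quad\text{in conditional probability}.\tag{1.5}$$

Let us compare these statements with earlier work. The bounds of [19] involve auxiliary critical levels. These have since been shown to equal $h_*$ by Duminil-Copin, Goswami, Rodriguez and Severo [4], and $u_*$ by the same authors with Teixeira [5]. Combined with [19], this gives (1.3) and the spherical shape for $\nu<\omega_d$, and for a large non-explicit thickening produced by a diagonal procedure.

For $\ell=0$, the cost of an excess of sites disconnected by interlacements from $S_N$ or $S_{2N}$ follows from Sznitman's work on the bubble set [21] together with [5]. For the walk, see [21] for upper bounds and [3] for lower bounds. The corresponding formula for the free field is conjectured in the Introduction of [21], and the case of $\mathcal C_\infty$ is left open in Remark 5.2 2) there. Theorem 8.1 proves both, because $\mathcal C_\infty\subseteq\mathcal C_{2N}\subseteq\mathcal C_N$ inside $B(0,N)$. The closest result to (1.5) that we know of is [2], which identifies the occupation profile when a prescribed body is disconnected.

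We now comment on the proofs. The upper bounds of [19] rest on the solidification of porous interfaces from [13], and those of [21] also use the enlargement of obstacles. We use neither. We cut space into boxes of side $N/n$, with $n$ fixed, and attach a local level to each box. Up to a superexponentially unlikely event, all but $n^{d-2}\log n$ boxes behave like the homogeneous model at their level, connectivity included. So few exceptions cannot form an interface. Raising the level to $s_*$ wherever $\mathcal C$ is absent therefore creates no jump in the limit, and does not increase the Dirichlet energy.

Several ingredients are borrowed. Superexponential replacement estimates go back to [7], and local functions of interlacements were treated in this spirit in [20]. Gluing clusters by their density is in the spirit of [14]. The counting of columns comes from [17, 18]. The coupling in Section 3 is a rejection-sampling variant of the soft local times of [15], as used in [18]. The comparison between the walk and interlacements in Section 4 appears, for disconnection events, in Li's note [9].

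The article is organized as follows. Section 2 collects known results and states three properties of the models. These are checked in Sections 3, 4 and 5. The remaining sections treat the models together: Section 6 establishes local equilibrium, Section 7 proves (1.1), and Section 8 proves (1.3)–(1.5).

Constants $c,C$ are positive and may vary. They depend only on $d$ and on the parameters fixed in the statement at hand.

## 2. Some useful facts

A level is *interior* if it lies in the interior of $\mathbb T$. Monotonicity of events refers to $\xi$, so connection events are decreasing. A *local event* $\mathcal A$ depends on the trace of $\mathcal V$ on a finite set, and we write $[\mathcal A]=\{x:\mathcal V-x\in\mathcal A\}$.

The laws $\mathbb P_t$ are ergodic and stochastically increasing, and $t\mapsto\mathbb P_t[\mathcal A]$ is continuous for local $\mathcal A$. If $\mathcal A$ is also monotone and non-empty, then $\sup_t\mathbb P_t[\mathcal A]=1$.

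Let $\mathcal S^R$ be the set of sites connected in $\mathcal V$ to a site at sup-distance $R$. Put $\pi(t)=\mathbb P_t[0\in\mathcal C_\infty]$ and $\pi_R(t)=\mathbb P_t[0\in\mathcal S^R]$. The function $\pi$ is positive and continuous on $\{t<s_*\}$, see [22] and Lemma A.1 of [1]. It vanishes above $s_*$ and tends to $1$ at the left end of $\mathbb T$. By monotonicity and Dini's theorem,
$$\pi_R\to\pi\ \text{ as }R\to\infty,\text{ uniformly on }\{|t-s_*|\ge\eta\},\text{ for each }\eta>0.\tag{2.1}$$
The monotone coupling gives $|\theta_k(t)-\theta_k(t')|\le(2k+1)^d|\pi(t)-\pi(t')|$ below $s_*$, so $\theta_k$ is continuous. By ergodicity, $\theta_k(t)\to0$ as $k\to\infty$ when $t<s_*$.

We use three further known results.

*Local uniqueness* (Theorem 1.2 of [5], and [4]). Let $t<t'<s_*$ be interior, and let $\mathcal V^{t'}\subseteq\mathcal V^t$ be the usual coupling of the sets $\mathcal V$ under $\mathbb P_{t'}$ and $\mathbb P_t$. For some $\gamma>0$ and all large $r$, with probability at least $1-e^{-r^\gamma}$,
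$$\begin{gathered}\mathcal V^{t'}\cap B(0,r)\text{ has a component of diameter}\ge r/5,\text{ and all its components}\\ \text{of diameter}\ge r/10\text{ are connected to each other in }\mathcal V^t\cap B(0,2r).\end{gathered}\tag{2.2}$$

*Disconnection.* If $A$ is a finite union of closed cubes in the interior of $D$, then
$$\liminf_N N^{2-d}\log\mathbb P[(NA)\cap\mathcal C_N=\emptyset]\ge-c_*\operatorname{cap}(A).\tag{2.3}$$
For interlacements this is [10], in the form (1.3) of [2]. For the walk see [8] and Theorem 1 of [9], and for the free field see [12]. We have inserted the equalities $u_{**}=u_*$ and $h_{**}=h_*$ from [5, 4].

*The quantitative isocapacitary inequality* [6]. For a non-empty bounded open set $U$,
$$\operatorname{cap}(U)\ge\operatorname{cap}(B_{|U|})\Big(1+c\min_y\big(|U\Delta(y+B_{|U|})|/|U|\big)^4\Big).\tag{2.4}$$

We turn to the notation for boxes. Given $L\ge1$ and $z\in\mathbb Z^d$, set
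$$B_z=(Lz+[0,L)^d)\cap\mathbb Z^d,\qquad \widetilde B_z=B(Lz,5L),\qquad d_z(S)=L^{-d}|S\cap B_z|.$$
The translate of an event $E$ by $Lz$ is written $E_z$. Let $m(t)=\mathbb E_t[\xi_0]$, which is $t^2$ or $t$ according to the model. The *local level* of $B_z$ is
$$\lambda_z=m^{-1}\Big(L^{-d}\sum_{x\in B_z}\xi_x\Big)\in\mathbb T.$$
A superscript $r$ indicates that $L$ is replaced by $r$.

Given $n\ge1$, let $\Lambda_n=B(0,n^2)$ and $Q_z=(z+[0,1)^d)/n$. For $f\in\mathcal H$ put $f_z=m^{-1}(n^d\int_{Q_z}m(f))$. Given also $N$, we take $L=\lceil N/n\rceil$ and say that $\xi$ *$\eta$-matches* $f$ if $|\lambda_z-f_z|\le\eta$ for all $z\in\Lambda_n$.

Here are the three properties to be checked. The Green operator of the walk is denoted by $G$.

**(P1)** For interior $t$ and $\varepsilon>0$ there is $c$ such that, for every finitely supported probability $\mu$,
$$\mathbb P_t[|\langle\mu,\xi\rangle-m(t)|>\varepsilon]\le2\exp\{-c/\|G\mu\|_\infty\}.$$

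**(P2)** For fixed $n\ge1$, $\eta>0$, $f\in\mathcal H$ and $M\ge0$,
$$\begin{aligned}&\liminf_N N^{2-d}\log\mathbb P[\xi\ \eta\text{-matches }f]\ge-\mathcal E(f),\\ &\limsup_N N^{2-d}\log\mathbb P[\xi\ \eta\text{-matches no }g\in\mathcal H\text{ with }\mathcal E(g)\le M]\le-M.\end{aligned}$$

**(P3)** For interior $a<b$ there are $K$ and $c$ such that the following holds for large $L$. Let $E$ be increasing and $F$ decreasing, both determined by $\xi$ in $\widetilde B_0$. Let $Z\subseteq\mathbb Z^d$ be a finite set whose points are at distance at least $K$ from each other and from $0$. Then, under $\mathbb P$ and under every $\mathbb P_t$, the event $\bigcap_{z\in Z}(E_z\cap F_z)$ has probability at most
$$\big(2\mathbb P_b[E]+2\mathbb P_a[F]+e^{-cL^{d-2}}\big)^{|Z|}.$$

## 3. Random interlacements

We write $P_x$ for the law of the walk $X$, and $H,\widetilde H,T$ for entrance, return and exit times. The equilibrium measure of a finite set $B$ is $e_B$, its mass is $|e_B|$, and $\bar e_B=e_B/|e_B|$.

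**Proposition 3.1.** *Random interlacements satisfy (P1)–(P3).*

*Proof.* By Theorem 2.1 of [16], $\mathbb E_t[e^{\langle V,\xi\rangle}]=\exp\{t^2\langle V,(I-GV)^{-1}1\rangle\}$ when $\|G|V|\|_\infty<1$. Take $V=\pm q\mu$ with $q=\delta/\|G\mu\|_\infty$ and $\delta\le\frac12$. The exponent is at most $\pm qt^2+2q\delta t^2$. Chebyshev's inequality with $\delta$ small gives (P1).

By Theorem 5.8 of [11], the restriction of $N^{-d}\sum_x\xi_x\delta_{x/N}$ to a closed box satisfies a large deviation principle at speed $N^{d-2}$ for the weak topology. The good rate function is the infimum of $\mathcal E(f)$ over the $f\in\mathcal H$ such that the measure has density $f^2$ on the box. (In [11], $f-s$ ranges over $H^1$. Cutting off at infinity and taking absolute values shows that the infimum is the same.) Apply this with $nL$ in place of $N$. The masses of the cubes $Q_z$ are continuous at every absolutely continuous measure, so (P2) follows.

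We turn to (P3). Choose $\delta\in(0,\frac12)$ with $(1-2\delta)^3b^2>a^2$, and put $U_z=B(Lz,KL/3)$ with $K$ large. Each time a trajectory enters some $\widetilde B_z$, $z\in Z$, we record its path until it leaves $U_z$. These excursions determine $\xi$ on $\bigcup_{z\in Z}\widetilde B_z$. We list them trajectory after trajectory, and claim that
$$\begin{gathered}\text{given the previous excursions, and given that the next one starts in }\widetilde B_z,\\ \text{its starting point has a density }p\in[1-\delta,1+\delta]\text{ with respect to }\bar e_{\widetilde B_z}.\end{gathered}\tag{3.1}$$

This is a standard estimate, see [18], and we recall why it holds. For $y$ in the outer boundary of $U_z$, the function $h=P_\cdot[X_{T_{U_z}}=y]$ is positive and harmonic in $U_z$. It therefore equals $(1+O(K^{-1/2}))h(Lz)$ on $B(Lz,\sqrt KL+1)$. From outside $B(Lz,\sqrt KL)$, the walk reaches $\widetilde B_z$ with probability $O(K^{-1/2})$. The Markov property at the exit from this ball gives, for $x\in\widetilde B_z$,
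$$P_x[X_{T_{U_z}}=y,\ T_{U_z}<\widetilde H_{\widetilde B_z}]=(1+O(K^{-1/2}))\,e_{\widetilde B_z}(x)\,h(Lz).$$
Decompose an incoming walk at its last visit to $U_z^c$ and reverse time. This yields (3.1). For the first excursion of a trajectory, let the starting point of the walk tend to infinity.

Take independent Poisson processes $\Pi_z$, $z\in Z$, of triples $(v,w,\zeta)$. The label $v\ge0$ and the mark $w\in[0,1]$ have Lebesgue intensity. The path $\zeta$ has intensity $P_{e_{\widetilde B_z}}$ and is stopped on leaving $U_z$. Whenever an excursion from $\widetilde B_z$ is needed, inspect the points of $\Pi_z$ not yet inspected, in the order of their labels. Accept the first one with $w\le p(\zeta_0)/(1+\delta)$. This produces excursions with the correct joint law, and every inspected point with $w\le1-2\delta$ is accepted.

Let $\tau_z$ be the last inspected label, or $0$ if there is none. Let $\xi_z^+$ be the occupation field of the points of $\Pi_z$ with $v\le b^2$. Let $\xi_z^-$ be that of the points with $v\le b^2$ and $w\le1-2\delta$. On $\widetilde B_z$ we have $\xi\le\xi_z^+$ if $\tau_z\le b^2$, and $\xi\ge\xi_z^-$ otherwise. Hence
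$$E_z\cap F_z\subseteq\{\xi_z^+\in E_z\}\cup\{\xi_z^-\in F_z\},$$
and the events on the right are independent as $z$ varies.

Under $\mathbb P_b$, the first excursions of the trajectories that meet $\widetilde B_z$ have an occupation field distributed as $\xi^+_z$. So $\{\xi_z^+\in E_z\}$ has probability at most $\mathbb P_b[E]$.

To bound the other event, run the construction under $\mathbb P_a$ with the single box $\widetilde B_z$. Write $e=|e_{\widetilde B_z}|\ge cL^{d-2}$ and $v_0=(1-2\delta)b^2$. For large $K$, the number of excursions is dominated by a sum of Poisson$(a^2e)$ many independent geometric variables of mean $1/(1-\delta)$. The number of points with $v\le v_0$ and $w\le1-2\delta$ is Poisson with mean $(1-2\delta)^2b^2e>a^2e/(1-2\delta)$.

By Chernoff bounds, $\tau_z\le v_0$ outside an event of probability $e^{-cL^{d-2}}$. In that case $\xi$ is dominated on $\widetilde B_z$ by the field of the points with $v\le v_0$, which has the law of $\xi_z^-$. So $\{\xi_z^-\in F_z\}$ has probability at most $\mathbb P_a[F]+e^{-cL^{d-2}}$. This proves (P3). $\square$

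## 4. The simple random walk

Property (P1) only involves interlacements. The proof of (P3) applies verbatim to a single walk from $0$, since $0$ lies in no $U_z$. It remains to prove (P2), for which we use the comparison of [9].

Fix $n$, and a box $B=B(0,CN)$ containing all $B_z$, $z\in\Lambda_n$. Let $\bar P=P_{\bar e_B}$.

**Lemma 4.1.** *There is $\varepsilon(t)$, tending to $0$ with $t$, such that the following holds for small $t>0$ and large $N$. If $E$ is determined by $\xi$ in $B$ and excludes $\xi|_B\equiv0$, then*
$$e^{-Ct^2N^{d-2}}\bar P[E]\le\mathbb P_t[E]\le6\,e^{CtN^{d-2}}\bar P[E]^{1-\varepsilon(t)}.$$

*Proof.* Under $\mathbb P_t$, the field in $B$ comes from a Poisson number of independent walks of law $\bar P$. This number has mean $q=t^2|e_B|\le Ct^2N^{d-2}$. Requiring it to be one gives the first bound.

Choose $U=B(0,C'N)$ so that, for $y$ in its outer boundary, $P_y[H_B<\infty]\le\frac12$ and $P_y[H_B<\infty,X_{H_B}=x]\ge c\,\bar e_B(x)$. This is possible by the argument for (3.1). Consider the list of excursions from $B$ to $U^c$, and let $J$ be its length.

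For $i$ independent walks, the concatenated list has density at most $\binom{J-1}{i-1}C^{i-1}$ with respect to the list of one walk. Indeed, one chooses the $i-1$ places where a new walk begins. At each of them the factor $P_y[H_B<\infty,X_{H_B}=x]$ is replaced by $P_y[H_B=\infty]\,\bar e_B(x)$.

Since $q^i/i!\le t^ie^{q/t}$, summing over $i\ge1$ gives $\mathbb P_t[E]\le e^{q/t}\bar E[(1+Ct)^J;E]$. Now $\bar E[(3/2)^J]\le6$. Hölder's inequality with $\varepsilon(t)=\log(1+Ct)/\log(3/2)$ concludes the proof. $\square$

**Proposition 4.2.** *The simple random walk satisfies (P2).*

*Proof.* By the local limit theorem, $\bar P[X_{N^2}=0]\ge cN^{-d}$ and $P_0[X_{N^2}=x]\ge cN^{-d}\bar e_B(x)$. Deleting a piece of trajectory of duration $N^2$ changes each $\lambda_z$ by a deterministic $o(1)$. By the Markov property, it thus suffices to prove (P2), for all $\eta$, under $\bar P$.

If $g\ge0$ and $g-t\in\dot H^1$, then $(g-t)_+$ belongs to $\mathcal H$, has energy at most $\mathcal E(g)$, and lies within $t$ of $g$. So the upper bound of (P2) for $\mathbb P_t$ and Lemma 4.1 give the upper bound for $\bar P$, with $-M+Ct^2$ in place of $-M$. Let $t\to0$.

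The lower bound is immediate if $f_z=0$ for all $z\in\Lambda_n$, as the event then has probability tending to one. Otherwise we may assume $\eta<\max_{z\in\Lambda_n}f_z$. Apply Lemma 4.1 to the event that $\xi$ $\eta$-matches $f$. For $t<\eta/2$, this event contains the event that $\xi$ $\frac\eta2$-matches $f+t$. Use (P2) for $\mathbb P_t$ and let $t\to0$. $\square$

## 5. The Gaussian free field

**Proposition 5.1.** *The Gaussian free field satisfies (P1)–(P3).*

*Proof.* The variance of $\langle\mu,\xi\rangle$ is at most $\|G\mu\|_\infty$, which gives (P1).

The vector $(\lambda_z-s)_{z\in\Lambda_n}$ is centered Gaussian. Its covariance, multiplied by $N^{d-2}$, converges to the positive definite matrix $\Sigma_{z,z'}=n^{2d}\int_{Q_z}\int_{Q_{z'}}g$, where $g$ is the Green function of $\frac1{2d}\Delta$. So the vector satisfies a large deviation principle at speed $N^{d-2}$ with rate
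$$\tfrac12\langle x,\Sigma^{-1}x\rangle=\min\{\mathcal E(f):f_z=s+x_z\text{ for }z\in\Lambda_n\}.$$
This gives (P2).

For (P3), take $K=100$, $U_z=B(Lz,20L)$ and $\delta=(b-a)/3$. Write $\xi=\psi_z+h_z$, where $h_z$ is harmonic in $U_z$ and equals $\xi$ outside. The fields $\psi_z$, $z\in Z$, are independent of each other and of $(h_z)_{z\in Z}$. Their law does not depend on the level.

Let $o_z$ be the oscillation of $h_z$ on $\widetilde B_z$. If $o_z\le\delta$, then $h_z\le b-\delta$ throughout $\widetilde B_z$, or $h_z\ge a+\delta$ throughout $\widetilde B_z$. Hence
$$E_z\cap F_z\subseteq\{\psi_z+b-\delta\in E_z\}\cup\{\psi_z+a+\delta\in F_z\}\cup\{o_z>\delta\}.\tag{5.1}$$
The variance of $h_z(x)$ is at most $CL^{2-d}$ on $B(Lz,10L)$. By the mean value inequality, $\mathbb E_t[\sup_{\widetilde B_z}|h_z-t|^2]\le CL^{2-d}$. For large $L$, we thus have $\sup_{\widetilde B_z}|h_z-t|\le\delta$ with probability at least $\frac12$. By independence, the first two events on the right of (5.1) have probabilities at most $2\mathbb P_b[E]$ and $2\mathbb P_a[F]$.

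For $Z'\subseteq Z$, let $\Psi=(\sum_{z\in Z'}o_z^2)^{1/2}$, so that $\mathbb E_t[\Psi^2]\le CL^{2-d}|Z'|$. Apply the mean value inequality to the discrete gradient of $h_z$. It bounds $o_z^2$ by $CL^{2-d}$ times the Dirichlet energy of $h_z$ on the edges meeting $U_z$, and this energy is at most that of $\xi$ on the same edges. So the seminorm $\Psi$ is $CL^{-(d-2)/2}$-Lipschitz for the Cameron–Martin norm. Gaussian concentration gives
$$\mathbb P_t[o_z>\delta\text{ for all }z\in Z']\le e^{-cL^{d-2}|Z'|}.$$
Sum over the set $Z'$ of indices where the third event of (5.1) occurs. This proves (P3). $\square$

## 6. Local equilibrium

From now on the three models are treated together.

A sequence $q_L$ is *small* if $q_L\le e^{-L^\gamma}$ for some $\gamma>0$ and all large $L$. It is *very small* if $q_L\le e^{-cL^{d-2}}$ for some $c$ and all large $L$.

An event $E$, depending on $L$, is *$q_L$-sparse* if there is $C$ with the following property. For large $L$, under $\mathbb P$ and every $\mathbb P_t$, for all finite $\Lambda\subseteq\mathbb Z^d$ and all integers $k\ge1$,
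$$\Pr[E_z\text{ occurs for at least }Ck\text{ indices }z\in\Lambda]\le C\binom{|\Lambda|}kq_L^k.\tag{6.1}$$
It is *sparse*, or *very sparse*, if $q_L$ can be chosen small, or very small. Both notions are stable under finite unions.

**Lemma 6.1.** *Let $a<b$ be interior, and let $E$ be determined by $\xi$ in $\widetilde B_0$. If $E$ is increasing, then $E\cap\{\lambda_0\le a\}$ is $(2\mathbb P_b[E]+e^{-cL^{d-2}})$-sparse. If $E$ is decreasing, then $E\cap\{\lambda_0\ge b\}$ is $(2\mathbb P_a[E]+e^{-cL^{d-2}})$-sparse.*

*Proof.* In the first case take $a'\in(a,b)$. By (P1), the decreasing event $F=\{\lambda_0\le a\}$ has very small $\mathbb P_{a'}$-probability. Any $2(2K+1)^dk$ indices contain a set $Z$ of size $k$ as in (P3). Apply (P3) with the levels $a'<b$, and sum over $Z$. The second case is symmetric. $\square$

**Lemma 6.2.** *Let $Y\in[0,1]$ be a function of $\xi$ in $\widetilde B_0$, and let $y:\mathbb T\to[0,1]$ be continuous with $\sup y=1$. Assume that $Y$ and $y$ are both non-decreasing, or both non-increasing. If $\mathbb P_t[Y>y(t)+\varepsilon]$ is small for all interior $t$ and $\varepsilon>0$, then $\{Y>y(\lambda_0)+\varepsilon\}$ is sparse for all $\varepsilon>0$. The same holds with "very small" and "very sparse".*

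*Proof.* The event is covered by the finitely many events $\{Y>\sigma+\frac\varepsilon2,\ y(\lambda_0)\le\sigma\}$ with $\sigma\in\frac\varepsilon2\mathbb Z\cap[0,1)$. Suppose that $y$ is non-decreasing and $\{y\le\sigma\}\neq\emptyset$. Then there are interior $a<b$ with $\{y\le\sigma\}\subseteq\{t\le a\}$ and $y(b)<\sigma+\frac\varepsilon4$. Apply Lemma 6.1 to $\{Y>\sigma+\frac\varepsilon2\}$. The other case is symmetric. $\square$

To check the assumption of Lemma 6.2 we use a smaller scale. Take
$$\tfrac{d-2}d<\beta<\tfrac{d-2}{d-1},\qquad r=\lfloor L^{1-\beta}\rfloor.$$
In the rest of this section, $\Lambda$ is the set of indices of the $r$-boxes meeting $[-L,2L)^d$. It is a cube with $n^d$ points, where $n$ is of order $L^\beta$. Thus $n^{d-1}\log n\ll L^{d-2}\ll n^d$.

**Lemma 6.3.** *Let $t$ be interior and $\varepsilon>0$. Each of the following holds outside an event of very small $\mathbb P_t$-probability.*

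(i) *Every coordinate projection of $\{z\in\Lambda:|\lambda_z^r-t|>\varepsilon\}$ to $\mathbb Z^{d-1}$ has at most $\varepsilon n^{d-1}$ points.*

(ii) *The event $E_z^r$ occurs for at most $2\varepsilon n^d$ indices $z\in\Lambda$. Here $E^r$ is a given event, determined by $\xi$ in $\widetilde B_0^r$, such that $\mathbb P_{t'}[E^r]\to0$ for some interior $t'$. We assume that $E^r$ is increasing and $t'>t$, or that $E^r$ is decreasing and $t'<t$.*

*Proof.* If (i) fails, there are $k=\lceil\varepsilon n^{d-1}/2\rceil$ boxes in distinct parallel columns whose averages deviate from $m(t)$ by more than $c$, all with the same sign. The uniform probability $\mu$ on their union satisfies
$$\|G\mu\|_\infty\le\frac{Cr^{2-d}}k\sum_{w\in\mathbb Z^{d-1},\,|w|_\infty\le n}(1+|w|)^{2-d}\le\frac{Cr^{2-d}n}k\le CL^{2-d}.$$
There are at most $n^{dk}=e^{o(L^{d-2})}$ choices for the boxes, so (P1) proves (i).

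For (ii) we may assume $\varepsilon<|t-t'|$. By (i), at most $\varepsilon n^d$ indices have $|\lambda^r_z-t|>\varepsilon$. By Lemma 6.1, the event $E^r\cap\{|\lambda_0^r-t|\le\varepsilon\}$ is $q_r$-sparse with $q_r\to0$. So the probability that it occurs at $\varepsilon n^d$ indices or more is at most $C2^{n^d}q_r^{cn^d}$, which is very small. $\square$

**Proposition 6.4.** *Let $\mathcal A$ be a local event and $\varepsilon>0$. For interior $t$, the probability $\mathbb P_t[|d_0([\mathcal A])-\mathbb P_t[\mathcal A]|>\varepsilon]$ is very small. Moreover, the event*
$$\Big\{\max_{|z|_\infty\le1}\big|d_z([\mathcal A])-\mathbb P_{\lambda_0}[\mathcal A]\big|>\varepsilon\Big\}$$
*is very sparse.*

*Proof.* By inclusion–exclusion and passage to complements, it suffices to bound upward deviations when $\mathcal A$ is monotone and non-empty. Let $E^r=\{d_0^r([\mathcal A])>\mathbb P_t[\mathcal A]+\varepsilon\}$. By continuity and the ergodic theorem, $\mathbb P_{t'}[E^r]\to0$ for all $t'$ near $t$. Lemma 6.3 (ii) then gives $d_0([\mathcal A])\le\mathbb P_t[\mathcal A]+C\varepsilon$ outside an event of very small probability, with $C=C(d)$. This proves the first claim. The second follows from Lemma 6.2. $\square$

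We now come to connectivity. Let $0<\eta\le\frac12$ and $L\ge2R$. An index $z$ is *$(\eta,R)$-good* if there is a connected set $\mathcal G_z\subseteq\mathcal V\cap\widetilde B_z$ such that
$$d_{z'}(\mathcal G_z)>(1-\eta)\,d_{z'}(\mathcal S^R)\quad\text{and}\quad d_{z'}(\mathcal G_z)\ge\pi(\lambda_z)-\eta\qquad\text{whenever }|z'-z|_\infty\le1.\tag{6.2}$$
We fix one such set for each good index. It has diameter at least $L$, so $\mathcal G_z\subseteq\mathcal S^R$. Two subsets of $\mathcal S^R\cap B_z$ that each contain more than half of it must intersect. Therefore
$$\mathcal G_z\cap\mathcal G_{z'}\ne\emptyset\quad\text{for neighboring good indices }z,z'.\tag{6.3}$$

Let $Y$ be the maximum of $\min_{|z|_\infty\le1}d_z(\mathcal G)$ over connected sets $\mathcal G\subseteq\mathcal V\cap\widetilde B_0$. It is a non-increasing function of $\xi$.

**Proposition 6.5.**

(i) *For interior $t<s_*$ and $\varepsilon>0$, the probability $\mathbb P_t[Y<\pi(t)-\varepsilon]$ is very small.*

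(ii) *For every level $a<s_*$, every $\eta\in(0,\frac12]$ and all large $R$, the event $\{\lambda_0\le a,\ 0\text{ is not }(\eta,R)\text{-good}\}$ is very sparse.*

*Proof.* In this proof, constants multiplying $\varepsilon$ depend only on $d$.

*Step 1: (i) holds with "small".* Choose $t<t'<t''<s_*$ with $\pi(t'')>\pi(t)-\varepsilon$. The event $\{d_0^r(\mathcal S^r)<\pi(t)-\varepsilon\}$ is increasing. Its $\mathbb P_{t''}$-probability tends to $0$, since $\mathcal S^r\supseteq\mathcal C_\infty$. Apply Lemma 6.3 (ii) at level $t'$. Outside an event of very small probability, the set $\mathcal S^r$ of $\mathcal V^{t'}$ has density at least $\pi(t)-C\varepsilon$ in each $B_z$ with $|z|_\infty\le1$.

Outside an event of small probability, (2.2) holds around every $x\in[-L,2L)^d$, at both scales $r$ and $\lceil r/2\rceil$. Each $\mathcal V^{t'}\cap B(x,\lceil r/2\rceil)$ then contains a connected set $K_x$ of diameter at least $r/10$. This set is connected in $\mathcal V^t\cap B(x,2r)$ to $K_{x'}$ for the neighbors $x'$ of $x$. It is also connected there to $x$ when $x\in\mathcal S^r$. So all of $\mathcal S^r\cap[-L,2L)^d$ lies in one component of $\mathcal V^t\cap\widetilde B_0$, and $Y\ge\pi(t)-C\varepsilon$.

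*Step 2: (i) implies (ii), and (i) with "small" implies (ii) with "sparse".* Take $\varepsilon<\eta\pi(a)/3$. By (2.1), $\pi_R\le\pi+\varepsilon$ on $\{t\le a\}$ for large $R$. Let $y\ge1-\pi$ be continuous and non-decreasing, equal to $1-\pi$ on $\{t\le a\}$ and to $1$ on $\{t\ge s_*\}$.

Apply Lemma 6.2 to $1-Y$ and $y$, and Proposition 6.4 to $\mathcal S^R$. Outside a very sparse (respectively sparse) event, $\lambda_0\le a$ implies
$$Y\ge\pi(\lambda_0)-\varepsilon,\qquad \max_{|z|_\infty\le1}d_z(\mathcal S^R)\le\pi(\lambda_0)+2\varepsilon.$$
By the choice of $\varepsilon$, these bounds imply (6.2).

*Step 3: (ii) with "sparse" implies (i).* Let $\varepsilon\le\frac12$ satisfy $t+\varepsilon<s_*$. Use (ii) at scale $r$, with $a=t+\varepsilon$ and $\eta=\varepsilon$. It gives (6.1) with $q_r=e^{-r^\gamma}$, where $\gamma$ does not depend on $\beta$. Choose $\beta$ so close to $\frac{d-2}{d-1}$ that $n^{d-1}r^\gamma\gg L^{d-2}$.

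Let $T$ be the set of $z\in\Lambda$ that are not good at scale $r$, or that have $|\lambda_z^r-t|>\varepsilon$. Combine (6.1), for $k=\lfloor cn^{d-1}\rfloor$, with Lemma 6.3 (i). Outside an event of very small probability, every coordinate projection of $T$ has at most $2\varepsilon n^{d-1}$ points.

Join two independent uniform points of $\Lambda$ by changing their coordinates one after the other. Each of the $d$ segments lies in a uniformly distributed column. So the path avoids $T$ with probability at least $1-2d\varepsilon$. Hence $\Lambda\setminus T$ has a component with at least $(1-2d\varepsilon)n^d$ points.

By (6.3), the union of the sets $\mathcal G_z^r$ over this component is connected. By (6.2), it witnesses $Y\ge\pi(t+\varepsilon)-C\varepsilon$. Since $\pi$ is continuous at $t$, (i) follows.

Steps 1, 2 and 3, followed by Step 2 again, prove the proposition. $\square$

**Corollary 6.6.** *There is $c_0>0$ such that $\mathbb P[d_0(\mathcal C_\infty)<c_0]$ is very small.*

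*Proof.* Let $t<s_*$ be interior and $\varepsilon=2^{-d-2}\pi(t)$. Fix $R$ with $\pi_R(t)<\pi(t)+\varepsilon$. Apply Propositions 6.4 and 6.5 at all the scales $L_i=2^iL$. Outside an event of very small $\mathbb P_t$-probability, we have $Y\ge\pi(t)-\varepsilon$ and $d_0(\mathcal S^R)\le\pi(t)+\varepsilon$ at each of these scales.

Let $\mathcal G^i\subseteq\mathcal S^R$ attain $Y$ at scale $L_i$. Then $\mathcal G^{i+1}$ misses at most $2\varepsilon L_{i+1}^d$ sites of $\mathcal S^R\cap[0,L_{i+1})^d$. This is less than $|\mathcal G^i\cap[0,L_i)^d|$. So consecutive sets intersect, and $\mathcal G^0\subseteq\mathcal C_\infty$.

This proves the claim when $\mathbb P=\mathbb P_s$. The occupation field of the walk is stochastically dominated by $\mathbb P_t[\,\cdot\mid\xi_0>0]$, and the event is increasing. So the claim holds for the walk too. $\square$

## 7. The large deviation principle

Fix $M\ge0$. For each large integer $j$, put $\eta=1/j$. Choose $R=R_j\ge j$ so that Proposition 6.5 (ii) holds with $a=s_*-\eta$. An index $z$ is *regular* if
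$$|d_z([\mathcal A])-\mathbb P_{\lambda_z}[\mathcal A]|\le\eta\quad\text{for all }\mathcal A\text{ determined by }\mathcal V\cap B(0,2R),\tag{7.1}$$
and if, in addition, $z$ is $(\eta,R)$-good in case $\lambda_z\le s_*-\eta$. By Propositions 6.4 and 6.5, irregularity is very sparse.

Let $L=\lceil N/n\rceil$, where $n=n_j\ge j$ is chosen below. We denote by $\mathcal T_{j,N}$ the event that
$$\Lambda_n\text{ contains at most }n^{d-2}\log n\text{ irregular indices, and}\tag{7.2}$$
$$|\mathcal C_\infty\cap[0,kN)^d|\ge c_0(kN)^d\quad\text{for all integers }k\ge k_0.\tag{7.3}$$

By (6.1), the probability that (7.2) fails is at most $C(j,n)\exp\{-c(j)N^{d-2}\log n\}$ for large $n$ and then large $N$. The constant $c(j)$ does not depend on $n$. By Corollary 6.6, the probability that (7.3) fails is at most $\exp\{-c(k_0N)^{d-2}\}$ for large $N$. We can therefore fix $k_0$, independent of $j$, and $n_j$ so that
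$$\limsup_N N^{2-d}\log\mathbb P[\mathcal T_{j,N}^c]\le-M-2\quad\text{for every }j.\tag{7.4}$$

The next statement is deterministic. It takes the place of the solidification estimates.

**Proposition 7.1** (filling). *Suppose that, for infinitely many $j$, we are given $N_j\ge jR_jn_j$ and a configuration $\xi^j\in\mathcal T_{j,N_j}$ that $\frac1j$-matches some $f^j\in\mathcal H$. Assume that $\sup_j\mathcal E(f^j)<\infty$. Then, along a subsequence, $f^j\to f\in\mathcal H$ in $L^2_{\rm loc}$, $\rho_{N_j}(\xi^j)\to\rho$ in $\mathcal M$, and the following hold.*

(i) *There is $\hat f$ such that $(\hat f,\rho)$ is admissible and $\hat f\in\{f,s_*\}$ a.e. Moreover,*
$$\mathcal E(\hat f)+\mathcal E(f-\hat f)=\mathcal E(f)\le\liminf_j\mathcal E(f^j).$$

(ii) *If $\ell<\infty$, then $\rho=1$ a.e. on $D\cap\{f>s_*\}$.*

(iii) *For each local event $\mathcal A$, the functions $y\mapsto1\{\lfloor N_jy\rfloor\in[\mathcal A]\}$ converge in $\mathcal M$ to $y\mapsto\mathbb P_{f(y)}[\mathcal A]$.*

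*Proof.* We pass to subsequences without further mention. By Rellich's theorem and the compactness of $\mathcal M$, the limits $f$ and $\rho$ exist, and $\mathcal E(f)\le\liminf\mathcal E(f^j)$.

Let $F^j$ be the step function equal to $f^j_z$ on $Q_z$. Write $\nabla_i^ng=n(g(\cdot+e_i/n)-g)$. For both forms of $m$, the map $g\mapsto g_z$ fixes constants and is $1$-Lipschitz for the normalized $L^2(Q_z)$-norm. With the Sobolev and Poincaré inequalities, this gives
$$\|\nabla_i^nF^j\|_2\le\|\partial_if^j\|_2\le C,\qquad\|F^j-s\|_{2d/(d-2)}\le C,\qquad\|F^j-f^j\|_2\le C/n.\tag{7.5}$$
In particular we may assume that $F^j\to f$ a.e.

*Step 1: construction of $\hat f$.* Put $a_j=s_*-2\eta$. A regular $z\in\Lambda_n$ with $f_z^j<a_j$ is good. Its set $\mathcal G_z$ is either contained in $\mathcal C$ or disjoint from $\mathcal C$. In the first case we call $z$ *linked*. For $z\in\Lambda_n$, define on $Q_z$
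$$\hat F^j=f_z^j\ \text{ if }z\text{ is linked},\qquad \hat F^j=a_j\ \text{ otherwise}.$$
The domains of these functions exhaust $\mathbb R^d$.

Let $z,z'$ be regular neighbors, with $z$ linked and $z'$ not linked. By (6.3) we must have $f^j_{z'}\ge a_j$, and hence $|f_z^j-a_j|\le|f_z^j-f_{z'}^j|$. So the increment of $\hat F^j$ between two regular neighbors never exceeds that of $F^j$. Therefore
$$|\nabla_i^n\hat F^j|\le|\nabla_i^nF^j|+n\big(C+|F^j-s|+|F^j(\cdot+e_i/n)-s|\big)1_T,\tag{7.6}$$
where $T$ is the union of the $Q_z$ such that $z$ or $z+e_i$ is an irregular index of $\Lambda_n$.

By (7.2), $|T|\le2n^{-2}\log n$. By Hölder's inequality and (7.5), the last term of (7.6) has $L^1$-norm at most $Cn|T|^{1/2+1/d}$, which tends to $0$.

It follows that the step functions $\hat F^j$ are bounded in $BV_{\rm loc}$. So they converge in $L^1_{\rm loc}$ and a.e. to some $\hat f$. Clearly $\hat f\le s_*$ and $\hat f\in\{f,s_*\}$ a.e. Passing to the limit in (7.6), in the sense of distributions, gives $\nabla\hat f\in L^2(\mathbb R^d)$. Now $\nabla\hat f=\nabla f$ a.e. on $\{\hat f=f\}$, and $\nabla\hat f=0$ a.e. on $\{\hat f=s_*\}$. This yields the identity in (i).

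We may assume that $\sum_jn_j^{-2}\log n_j<\infty$. Then, for a.e. $y$, the index $z=\lfloor n_jy\rfloor$ is regular for large $j$, and $\lambda_z\to f(y)$. With (7.1), this proves (iii). Moreover, a.e. $y$ falls under one of three cases:

(a) $\hat f(y)=f(y)<s_*$. Then $z$ is linked for large $j$.

(b) $f(y)<s_*=\hat f(y)$. Then, for large $j$, $z$ is good and $\mathcal G_z\cap\mathcal C=\emptyset$.

(c) $f(y)\ge s_*=\hat f(y)$.

*Step 2: $\hat f\in\mathcal H$.* Since $\nabla\hat f\in L^2$ and $d\ge3$, there is a constant $s'$ with $\hat f-s'\in\dot H^1$. Suppose that $s'\ne s$. Then (b) holds outside a set of finite measure $v$.

In case (b) we have $d_z(\mathcal C_\infty)\le\eta$, by (6.2) and the inclusion $\mathcal C_\infty\subseteq\mathcal C\cap\mathcal S^R$. So for each $k$, the density of $\mathcal C_\infty$ in $[0,kN_j)^d$ has upper limit at most $v/k^d$. For large $k$ this contradicts (7.3).

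*Step 3: the density of the hole.* Let $y$ be interior to $D$, and let $k\ge0$ be a fixed integer. Write $w_j^k(y)$ for the density in $B_z$ of the sites at distance more than $k$ from $\mathcal C$. Define $v_j^k(y)$ in the same way, with $\mathcal S^R$ in place of $\mathcal C$. Since $n_j\to\infty$ and $n_jL/N_j\to1$, the functions $w_j^{\ell_{N_j}}$ converge weakly to $\rho$.

By (7.1), $v_j^k(y)$ is within $\eta$ of $\mathbb P_{\lambda_z}[B(0,k)\cap\mathcal S^R=\emptyset]$. Using (2.1) and monotonicity in the level, we get
$$v_j^k\to\theta_k(f)\ \text{ on }\{f<s_*\},\qquad \liminf_jv_j^k\ge\theta_k(s_*)\ \text{ on }\{f=s_*\},\qquad v_j^k\to1\ \text{ on }\{f>s_*\}.$$
For large $j$, the boxes $B_{z'}$ with $|z'-z|_\infty\le1$ lie in $B(0,N-R-1)$. In these boxes $\mathcal C\subseteq\mathcal S^R$, and hence $w_j^k\ge v_j^k$. In addition, (6.2) gives
$$w_j^k-v_j^k\le3^d(2k+1)^d\eta\ \text{ in case (a)},\qquad 1-w_j^k\le3^d(2k+1)^d\eta\ \text{ in case (b)}.$$

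If $\ell<\infty$, take $k=\ell$. Fatou's lemma shows that $(\hat f,\rho)$ is admissible and that (ii) holds. If $\ell=\infty$, then in case (a)
$$\limsup_jw_j^{\ell_{N_j}}(y)\le\inf_k\theta_k(f(y))=0.$$
So $\rho=0$ a.e. on $\{\hat f<s_*\}$, which is admissibility. $\square$

We record how the proposition is used. Let $\mathcal B_N$ be events with $\limsup_NN^{2-d}\log\mathbb P[\mathcal B_N]\ge-M$. By (P2) and (7.4),
$$\text{there are }N_j,\xi^j,f^j\text{ as in Proposition 7.1, with }\xi^j\in\mathcal B_{N_j}\text{ and }\mathcal E(f^j)\le M+1/j.\tag{7.7}$$

**Theorem 7.2** (upper bound). *The minimum in (1.1) is attained when it is finite, and $I_\ell$ is lower semicontinuous. For every closed $\mathcal F\subseteq\mathcal M$,*
$$\limsup_NN^{2-d}\log\mathbb P[\rho_N\in\mathcal F]\le-\inf_{\mathcal F}I_\ell.$$

*Proof.* Let $(f^k,\rho^k)$ be admissible pairs of bounded energy, with $\rho^k\to\rho$. Along a subsequence, $f^k\to f\in\mathcal H$ a.e. and $\mathcal E(f)\le\liminf\mathcal E(f^k)$. The non-negative functions $\rho^k-\theta_\ell(f^k)$ converge weakly to $\rho-\theta_\ell(f)$. They tend to $0$ a.e. on $\{f<s_*\}$. So $(f,\rho)$ is admissible, which proves the first two claims.

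Suppose that the left side of the bound equals $-M>-\infty$. Then (7.7) and Proposition 7.1 produce $\rho\in\mathcal F$ with $I_\ell(\rho)\le\mathcal E(\hat f)\le M$. $\square$

For the lower bound we reduce to simple profiles. A pair $(f,A)$ is *simple* if:

- $A$ is a finite, possibly empty, union of disjoint closed cubes in the interior of $D$;
- $f\in\mathcal H$ is Lipschitz, with $f>s_*$ in the interior of $A$ and $f<s_*$ outside $A$.

Its profile $\rho_{f,A}$ equals $1$ on $A$ and $\theta_\ell(f)$ on $D\setminus A$.

**Lemma 7.3.** *If $(f,\rho)$ is admissible, there are simple pairs $(f^k,A_k)$ with $\rho_{f^k,A_k}\to\rho$ and $\limsup_k\mathcal E(f^k)\le\mathcal E(f)$.*

*Proof.* Take smooth compactly supported $h_k\to f-s$ in $\dot H^1$. Let $g^k$ be the truncation of $s+(1+\varepsilon_k)h_k$ to $\mathbb T\cap(-\infty,s_*]$. Let $O_k$ be the open set of interior points of $D$ where $s+(1+\varepsilon_k)h_k>s_*$. If $\varepsilon_k\to0$ slowly enough, then
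$$g^k\to f\text{ in measure on }D,\qquad\limsup_k\mathcal E(g^k)\le\mathcal E(f),\qquad|(D\cap\{f=s_*\})\setminus O_k|\to0.$$

Write $\rho=\theta_\ell(f)+\chi(1-\theta_\ell(f))$ with $0\le\chi\le1_{\{f=s_*\}}$. Each $\chi1_{O_k}$ is a weak limit of indicators of finite unions of disjoint closed cubes in $O_k$. We can thus choose such unions $A_k$ with $1_{A_k}\to\chi$. Then $\theta_\ell(g^k)+1_{A_k}(1-\theta_\ell(g^k))\to\rho$.

Let $\sigma_k$ be the signed distance to $\partial A_k$, positive inside $A_k$ and truncated at $-1$. Set $f^k=g^k+\delta_k\sigma_k(g^k-s)_+$ with $0<\delta_k<1$. The pair $(f^k,A_k)$ is simple, and the claim holds if $\delta_k\to0$ fast enough. $\square$

**Theorem 7.4** (lower bound). *For every open $\mathcal O\subseteq\mathcal M$,*
$$\liminf_NN^{2-d}\log\mathbb P[\rho_N\in\mathcal O]\ge-\inf_{\mathcal O}I_\ell.$$

*Proof.* By Lemma 7.3, it suffices to prove the bound $-\mathcal E(f)$ for each simple pair $(f,A)$ with $\rho_{f,A}\in\mathcal O$.

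*The case $\ell<\infty$.* Take $M=\mathcal E(f)$. We claim that, for some $j$ and all large $N$, every $\xi\in\mathcal T_{j,N}$ that $\frac1j$-matches $f$ has $\rho_N\in\mathcal O$. Granting this, (P2) and (7.4) give the bound.

If the claim fails, Proposition 7.1 applies with $f^j=f$ and gives a limit $\rho\notin\mathcal O$. On the connected open set $A^c$, the function $(s_*-\hat f)/(s_*-f)$ belongs to $H^1_{\rm loc}$ and takes values in $\{0,1\}$. So it is constant. The constant is $1$, because $\hat f\in\mathcal H$. Thus $\hat f=f<s_*$ off $A$, and $\rho=\theta_\ell(f)$ on $D\setminus A$. By Proposition 7.1 (ii), $\rho=1$ on $A$. So $\rho=\rho_{f,A}\in\mathcal O$, a contradiction.

*The case $\ell=\infty$.* Now $\rho_{f,A}=1_A$ and $c_*\operatorname{cap}(A)\le\mathcal E(f)$. Apply (2.3) to the closed sup-norm $\delta$-neighborhood of $A$, use $\ell_N=o(N)$, and let $\delta\to0$. This gives
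$$\liminf_NN^{2-d}\log\mathbb P[\rho_N\ge1_A]\ge-c_*\operatorname{cap}(A).$$
The equilibrium potential of $A$ is the unique minimizer for $\operatorname{cap}(A)$, and it is smaller than $1$ off $A$. By (1.2), $I_\infty>c_*\operatorname{cap}(A)$ on the compact set $\{\rho\ge1_A\}\setminus\mathcal O$. By Theorem 7.2, the contribution of this set is negligible. $\square$

## 8. Volume, shape and interior of the hole

Let $\bar\theta_\ell$ equal $\theta_\ell$ below $s_*$, and $1$ at $s_*$. For $0<\nu<2^d$, put
$$J_\ell(\nu)=\min\Big\{\mathcal E(f):f\in\mathcal H,\ s\le f\le s_*,\ \int_D\bar\theta_\ell(f)\ge\nu\Big\}.$$
Replacing $f$ by $f\vee s$ shows that this is the minimum of $I_\ell$ on the compact set $\{\int\rho\ge\nu\}$. In particular $J_\infty(\nu)=c_*\Gamma(\nu)$, and the minimum defining $\Gamma(\nu)$ is attained. We call its minimizers *optimal sets*.

**Theorem 8.1** (volume). *Let $0<\nu<2^d$. For every $\ell\le\infty$,*
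$$\lim_NN^{2-d}\log\mathbb P[|\mathcal W_N|\ge\nu N^d]=-J_\ell(\nu).$$
*For finite $\ell$ one has $J_\ell(\nu)<c_*\Gamma(\nu)$. If $\nu\le\omega_d$, the optimal sets are the Euclidean balls of volume $\nu$ contained in $D$, up to null sets. If $\nu>\omega_d$, then $\Gamma(\nu)>\operatorname{cap}(B_\nu)$.*

*Proof.* Note that $\int\rho_N=N^{-d}|\mathcal W_N|$. In view of (1.1), we must check that the infimum of $I_\ell$ over $\{\int\rho>\nu\}$ is also $J_\ell(\nu)$.

Let $f$ attain $J_\ell(\nu)$. We may assume that $\int_D\bar\theta_\ell(f)=\nu<2^d$. Then $D$ contains arbitrarily small balls on which $\bar\theta_\ell(f)$ is not a.e. equal to $1$. Let $h$ be the equilibrium potential of such a ball, and replace $f$ by $f\vee(s+(s_*-s)h)$. This strictly increases the integral. It raises the energy by at most $c_*$ times the capacity of the ball. The limit follows.

Next let $A$ be optimal, and let $h$ attain $\operatorname{cap}(A)$. The function $h$ is superharmonic, non-zero and $[0,1]$-valued, so $h\ge c$ on $2D$. For $\frac12\le\gamma<1$, put $f=s+(s_*-s)h(\cdot/\gamma)$. Its energy is $\gamma^{d-2}c_*\Gamma(\nu)$. If $\ell<\infty$, then $\theta_\ell$ is positive at interior levels, so
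$$\int_D\bar\theta_\ell(f)\ge\gamma^d\nu+c'(2^d-\gamma^d\nu),$$
with $c'>0$ independent of $\gamma$. The right side exceeds $\nu$ for $\gamma$ near $1$. Hence $J_\ell(\nu)<c_*\Gamma(\nu)$.

Finally, take smooth compactly supported $h_k\to h$ in $\dot H^1$. Put $U_k=\{h_k>1-\varepsilon_k\}$, with $\varepsilon_k\to0$ slowly. Then $|A\setminus U_k|\to0$ and $\limsup\operatorname{cap}(U_k)\le\operatorname{cap}(A)$. By (2.4), $\operatorname{cap}(A)\ge\operatorname{cap}(B_\nu)$.

In case of equality, $|U_k|\to\nu$ and the asymmetry of $U_k$ in (2.4) tends to $0$. So $A$ is a ball of volume $\nu$. Such a ball fits in $D$ exactly when $\nu\le\omega_d$. $\square$

A sequence of integers $\ell_N\ge0$ that does not tend to infinity is constant along a subsequence. So Theorem 8.1 proves (1.4) as well as (1.3).

**Theorem 8.2** (shape and interior). *Let $\ell=\infty$, $0<\nu<2^d$ and $\varepsilon>0$, and let $\mathcal A$ be a local event. For large $N$, conditionally on $|\mathcal W_N|\ge\nu N^d$, the following hold with probability at least $1-e^{-cN^{d-2}}$.*

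(i) *There is an optimal set $A$ with $\|\rho_N-1_A\|_{L^1(D)}<\varepsilon$.*

(ii) $\big|\,|\mathcal W_N\cap[\mathcal A]|/|\mathcal W_N|-\mathbb P_{s_*}[\mathcal A]\,\big|<\varepsilon$.

*Proof.* By scaling, $\Gamma(\gamma^d\nu)\le\gamma^{d-2}\Gamma(\nu)$ for $\gamma<1$, so $\Gamma$ is strictly increasing. If $\rho$ minimizes $I_\infty$ on $\{\int\rho\ge\nu\}$, we must therefore have $|\{\rho>0\}|=\nu$. So $\rho$ is the indicator of an optimal set.

On $\mathcal M$, the map $\rho\mapsto\|\rho-1_A\|_1=\int_A(1-\rho)+\int_{D\setminus A}\rho$ is weakly continuous. The profiles of mass at least $\nu$ that violate (i) thus form a compact set, on which $I_\infty>J_\infty(\nu)$. Theorems 7.2 and 8.1 give (i).

Let $\mathcal B_N$ be the event that $|\mathcal W_N|\ge\nu N^d$ and (ii) fails. If the claimed bound is false, then (7.7) applies with $M=J_\infty(\nu)$. Proposition 7.1 gives $\int\rho\ge\nu$ and
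$$M\le I_\infty(\rho)\le\mathcal E(\hat f)\le\mathcal E(\hat f)+\mathcal E(f-\hat f)\le M.$$
So $f=\hat f$, and $\rho=1_A$ for an optimal set $A$. By admissibility, $f=s_*$ a.e. on $A$. Since the limit is an indicator, $\rho_{N_j}\to1_A$ in $L^1$. Proposition 7.1 (iii) now yields
$$N_j^{-d}|\mathcal W_{N_j}\cap[\mathcal A]|\to\nu\,\mathbb P_{s_*}[\mathcal A],\qquad N_j^{-d}|\mathcal W_{N_j}|\to\nu.$$
This contradicts $\xi^j\in\mathcal B_{N_j}$. $\square$

**Remark 8.3.**

1) Take $\mathcal A=\{0\in\mathcal S^R\}$ in Theorem 8.2. The fraction of sites of the hole that are connected to distance $R$ converges to $\pi_R(s_*)$, which decreases to $\pi(s_*)$ as $R\to\infty$. So large components of $\mathcal V$ fill a vanishing fraction of the hole if and only if the critical model does not percolate.

2) Our results do not decide whether the hole contains components of diameter of order $N$. They also leave open whether the optimal set is unique when $\nu>\omega_d$. $\square$
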